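\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\prox}{\mathrm{prox}}
\newcommand{\dH}{\mathsf{H}}
\newcommand{\dTV}{\mathsf{TV}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{rem}[theo]{Remark}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{hyp}[theo]{Assumption}

\begin{document}

\title{Sharp convergence rates of the projected and proximal Langevin algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We analyze splitting schemes for sampling log-concave measures whose potential may be non-smooth and infinite. For the uniform measure on a convex body of $\R^d$ which lies between balls of radii $1$ and $R$, we prove that the projected Langevin algorithm reaches accuracy $\eps$ in Hellinger distance, hence in total variation, after $O(d^2R^2\eps^{-4}\log(1/\eps))$ steps from any initial point. The total variation bound of Bubeck, Eldan and Lehec, who asked for an improvement, is $\tilde O(d^7R^6\eps^{-8})$. Up to the logarithm, our bound is optimal for this algorithm in all parameters for the Hellinger distance, and in $d$ and $R$ for total variation.

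The schemes are treated as integrators of an auxiliary equation which depends on the step size $h$, following an idea of Br\'ehier and Gouden\`ege. For arbitrary convex potentials, we show that the worst-case bias in total variation is exactly of order $d^{1/2}h^{1/4}$. With decreasing step sizes, $\tilde O(d^2\eps^{-4})$ proximal steps suffice for every isotropic log-concave measure, without a warm start.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We consider in this article time discretizations of the Langevin equation
\[
dX(t)\in-\partial V(X(t))dt+\sqrt2\,dW(t),\quad t\ge0,
\]
where $W$ is a Wiener process in $\R^d$ and the potential $V:\R^d\to\R\cup\{+\infty\}$ is convex.

Its invariant distribution is the log-concave measure $\mu\propto e^{-V}$. Sampling such measures is a basic task in Bayesian statistics and in the computation of volumes, and in both cases $V$ is often singular. The main example is the uniform measure on a convex body $K$. Then $V=0$ on $K$, $V=+\infty$ elsewhere, and $X$ is a reflected Brownian motion.

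\medskip

Our objective is to determine the number of steps needed by the standard splitting schemes, as a function of the dimension and of the accuracy. If $h>0$ is the step size and $(\xi_n)_{n\ge1}$ are independent standard Gaussian vectors, they read
\begin{equation}\label{eq:scheme}
Y_{n+1}=X_n+\sqrt{2h}\,\xi_{n+1},\qquad X_{n+1}=\Phi_h(Y_{n+1}),
\end{equation}
where $\Phi_h$ approximates the gradient flow of $V$. When $\Phi_h$ is the proximal map of $hV$, this is the proximal Langevin algorithm of~\cite{Pereyra}. When $\Phi_h$ is the projection on $K$, followed by a gradient step for the finite part of $V$, this is the projected Langevin algorithm of Bubeck, Eldan and Lehec~\cite{BEL}.

Let $K$ lie between balls of radii $1$ and $R$. It is proved in~\cite{BEL} that $\tilde O(d^7R^6\eps^{-8})$ steps give a total variation error $\eps$ for the uniform measure, where $\tilde O$ hides logarithmic factors. For a potential which is $L$-Lipschitz on $K$, with a $\beta$-Lipschitz gradient, the bound is $\tilde O(R^6\max(d,RL,R\beta)^{12}\eps^{-12})$. The problem of improving the dependence on $d$ and $\eps$ is raised there, and experiments are reported in which the algorithm performs at least as well as hit-and-run. The latter needs $\tilde O(d^2R^2)$ steps from a warm start, that is, from a law with bounded density with respect to $\mu$, and $\tilde O(d^3R^2)$ steps from an interior point~\cite{LV06}.

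Several approaches have been developed since. Lehec~\cite{Lehec} refined the pathwise analysis of~\cite{BEL}. For the uniform measure, with logarithmic Sobolev constant $C_{LS}$, he obtains a Wasserstein error $\eps$ in $\tilde O(C_{LS}^3d^3\eps^{-4})$ steps. Altschuler and Talwar~\cite{AT} showed that the scheme approaches its own invariant law in $O(R^2/h)$ steps, which leaves the bias to be estimated. If the projection is replaced by a penalization, total variation bounds of orders $d^5$ and $d^{3.5}$ are obtained in~\cite{BDMP} and~\cite{REKC}. The works closest to ours view~\eqref{eq:scheme} as an optimization method on the space of measures, see Durmus, Majewski and Miasojedow~\cite{DMM}, and also~\cite{Bernton,SR}. They require a finite potential, or a Sobolev condition on $e^{-V}$, and this excludes uniform measures on convex bodies.

\medskip

Our main results are Theorems~\ref{th:constant} to~\ref{th:lower}. For the projected algorithm, we show that
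\[
O\bigl(R^2\bigl((d+RL)^2\eps^{-4}+\beta\bigr)\log(1/\eps)\bigr)
\]
steps give a Hellinger error $\eps$, from any initial point. For uniform measures ($L=\beta=0$) we prove a lower bound which matches up to the logarithm. The upper bound follows from a bias estimate of order $d^{1/2}h^{1/4}$, valid for all convex potentials after a normalization. We prove that this order is attained in total variation.

We also show that, with decreasing step sizes, every isotropic log-concave measure is sampled in $\tilde O(d^2\eps^{-4})$ proximal steps, starting from a single point. A quadratic dependence on $d$ is known for other algorithms from a warm start, see for instance~\cite{KVZ}. The cold start bounds that we know of, such as~\cite{KV,LeeV}, are of order at least $d^{5/2}$. This comparison only concerns the number of iterations as a function of $d$: those algorithms use a weaker oracle, and depend logarithmically on $\eps$.

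The starting point is an idea of Br\'ehier and Gouden\`ege~\cite{BG1,BG2}, developed for the stochastic Allen--Cahn equation. A splitting scheme is an Euler scheme for an auxiliary equation with drift $\Psi_h=(\Phi_h-I)/h$. The Lipschitz constant of $\Psi_h$ blows up as $h\to0$, but its one-sided bound does not. One therefore decomposes the error through the auxiliary equation, and uses only one-sided bounds and the Lipschitz continuity of $\Phi_h$. Here the auxiliary equation has an explicit invariant measure $\mu_h$. We insert it in the telescoping argument of~\cite{DMM}. The entropy of the scheme relative to $\mu$ may be infinite, but its entropy relative to $\mu_h$ is bounded by the logarithm of a ratio of normalizing constants (Proposition~\ref{propo:entropy}). The other new ingredients are a transport inequality which links $\mu_h$ and $\mu$ (Theorem~\ref{th:transport}), and a convex potential for which the scheme creates a systematic force along the boundary (Lemma~\ref{lem:force}).

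\medskip

Section~\ref{sec:setting} contains the assumptions and the definition of the schemes, and Section~\ref{sec:results} the statements. The auxiliary measure and the Kolmogorov equation of the scheme are studied in Section~\ref{sec:aux}. The upper bounds are proved in Sections~\ref{sec:constant} and~\ref{sec:decreasing}, and the lower bounds in Sections~\ref{sec:box} and~\ref{sec:lower}.

\section{Setting}\label{sec:setting}

The letters $c,C$ denote positive universal constants, whose values may change. For probability measures $\rho,\nu$ on $\R^d$, we write $W_2(\rho,\nu)$ for the Wasserstein distance, $\KL(\rho|\nu)$ for the relative entropy, and $\Ent(\rho)=\int\rho\log\rho\,dx$. The total variation and Hellinger distances are
\[
\dTV(\rho,\nu)=\sup_B|\rho(B)-\nu(B)|,\qquad \dH(\rho,\nu)^2=\int\bigl(\sqrt{d\rho}-\sqrt{d\nu}\bigr)^2.
\]
Recall that $\frac12\dH^2\le\dTV\le\dH$, that $\dH^2\le\KL$ and that $2\dTV^2\le\KL$. We also use the entropy inequality $\int\varphi\,d\rho\le\KL(\rho|\nu)+\log\int e^\varphi d\nu$.

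\subsection{Assumptions}

\subsubsection{Potential}

\begin{hyp}\label{ass:V}
One has $V=f+g$ and $Z=\int e^{-V}dx\in(0,\infty)$. The function $g:\R^d\to\R\cup\{+\infty\}$ is convex and lower semicontinuous, and $K$ denotes the closure of $\{g<\infty\}$. The function $f:K\to\R$ is convex, and has a Borel selection of subgradients, denoted by $\nabla f$, with $|\nabla f|\le L$ on $K$.
\end{hyp}

We set $\mu=Z^{-1}e^{-V}dx$. The choice $f=0$ covers all log-concave densities. The function $V$ is bounded below, and we assume in Sections~\ref{sec:aux} to~\ref{sec:decreasing}, without loss of generality, that $\inf V=0$.

\subsubsection{Geometry}

\begin{hyp}\label{ass:ball}
One has $V\le\inf V+M$ on a closed ball with center $x_\star$ and radius $r>0$.
\end{hyp}

Both assumptions are in force throughout. The second one always holds for some $M$ and $r$, and only serves to define
\begin{equation}\label{eq:delta}
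\Lambda=\frac{d+M}{r},\qquad \delta(h)=2\Lambda\sqrt h+(\Lambda^2+L^2)h.
\end{equation}
There are two main examples.
\begin{itemize}
\item In the \emph{projected case}, $g=0$ on $K$, and $K$ lies between balls of radii $r$ and $R$. One may take $M=2RL$, so that $\Lambda=d/r$ for the uniform measure.
\item If $\mu$ is isotropic (centered, with identity covariance), one may take $r=1/9$ and $M\le Cd$ by~\cite[Theorem~5.14]{LV07}, so that $\Lambda\le Cd$.
\end{itemize}

\subsubsection{Functional inequalities}

Let $\sigma^2$ be an upper bound for the Poincar\'e constant of $\mu$: $\mathrm{Var}_\mu(\varphi)\le\sigma^2\int|\nabla\varphi|^2d\mu$ for smooth $\varphi$. In the isotropic case one may take $\sigma^2=C\log(1+d)$, see~\cite{Klartag}. Set $\vartheta(s)=\min(s,s^2)$ for $s\ge0$. We use two known inequalities.

\begin{itemize}
\item Let $\lambda,\nu$ have finite second moments, with $\Ent(\nu)<\infty$, and let $\rho$ be the convolution of $\lambda$ with $\mathcal N(0,2hI)$. Then, by~\cite[Lemma~5]{DMM} (see also~\cite[Chapter~11]{AGS}),
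\begin{equation}\label{eq:heat}
W_2(\rho,\nu)^2\le W_2(\lambda,\nu)^2-2h\bigl(\Ent(\rho)-\Ent(\nu)\bigr).
\end{equation}
\item By~\cite[Section~5]{BGL}, there is a universal constant $c_0\in(0,\frac1{16}]$ such that, for every bounded continuous $\varphi$,
\begin{equation}\label{eq:BGL}
\int e^{Q\varphi}d\mu\le e^{\int\varphi\,d\mu},\qquad Q\varphi(y)=\inf_{z}\Bigl(\varphi(z)+c_0\vartheta\bigl(|y-z|/\sigma\bigr)\Bigr).
\end{equation}
\end{itemize}

\subsection{Splitting schemes}

Let $\prox_{hg}(y)$ be the minimizer of $x\mapsto g(x)+\frac{|x-y|^2}{2h}$. This defines a $1$-Lipschitz map with values in $K$. Set
\[
\Phi_h(y)=\prox_{hg}(y)-h\nabla f\bigl(\prox_{hg}(y)\bigr).
\]
The first scheme is~\eqref{eq:scheme}, with a constant step size. We denote by $\rho_n$ the law of $Y_n$. In the projected case, $\prox_{hg}$ is the projection $\Pi$ on $K$, and $\overline X_n=\Pi(Y_n)$ satisfies
\[
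\overline X_{n+1}=\Pi\bigl(\overline X_n-h\nabla f(\overline X_n)+\sqrt{2h}\,\xi_{n+1}\bigr).
\]
This is the algorithm of~\cite{BEL}. Since $\Pi$ preserves $\mu$, any upper bound on $\dH(\rho_n,\mu)$ also holds for the law of $\overline X_n$.

The second scheme has $J$ stages, with parameters $(h_j,N_j)_{1\le j\le J}$. Stage $j$ runs~\eqref{eq:scheme} with step size $h_j$ and returns $Y_n$, where $n$ is drawn uniformly in $\{1,\ldots,N_j\}$, independently of everything else. The initial value $X_0$ is a given point for the first stage, and is the output of the previous stage afterwards.

\subsection{Auxiliary equation}

Introduce the Moreau envelope of $V$ and its Gibbs measure:
\[
V_h(y)=\min_x\Bigl(V(x)+\frac{|x-y|^2}{2h}\Bigr),\qquad Z_h=\int e^{-V_h}dy,\qquad \mu_h=Z_h^{-1}e^{-V_h}dy.
\]
The function $V_h$ is convex, grows at most quadratically, and satisfies $\inf V\le V_h\le V$. The measure $\mu_h$ is invariant for
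\begin{equation}\label{eq:aux}
dX^{(h)}(t)=-\nabla V_h(X^{(h)}(t))dt+\sqrt2\,dW(t).
\end{equation}
If $f=0$, then $\Psi_h=(\Phi_h-I)/h=-\nabla V_h$, and $Y_{n+1}=Y_n+h\Psi_h(Y_n)+\sqrt{2h}\,\xi_{n+1}$ is the Euler scheme for~\eqref{eq:aux}. The usual error bounds do not help, because the Lipschitz constant of $\nabla V_h$ may be equal to $1/h$. We use the same measure $\mu_h$ when $f\neq0$.

\section{Convergence results}\label{sec:results}

We begin with the upper bounds.

\begin{theo}\label{th:constant}
Assume that $\nabla f$ is $\beta$-Lipschitz on $K$ and that $\beta h\le1$. The Markov chain $(Y_n)_{n\ge1}$ has a unique invariant law $\rho^h$, and
\begin{equation}\label{eq:bias}
\KL(\rho^h|\mu_h)\le\delta(h),\qquad \dTV(\rho^h,\mu)\le\dH(\rho^h,\mu)\le2\sqrt{\delta(h)}.
\end{equation}
Assume in addition that $K$ is contained in a ball of radius $R$. Let $\eps\in(0,1)$ and
\[
h=2^{-12}\min\Bigl(\frac{\eps^4}{\Lambda^2},\frac{\eps^2}{L^2},\frac1\beta\Bigr).
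\]
Then $\dH(\rho_n,\mu)\le\eps$ for every initial condition and every $n\ge CR^2h^{-1}\log(2/\eps)$.
\end{theo}

The next result requires neither smoothness of $f$ nor boundedness of $K$.

\begin{theo}\label{th:decreasing}
Let $x\in\R^d$, $D_0\ge\int|x-z|\mu(dz)$, $\eps\in(0,1)$ and $J=\lceil\log_2(2+D_0\sigma^{-1}\eps^{-2})\rceil$. The scheme with $J$ stages and parameters~\eqref{eq:parameters}, started at $x$, has an output law $\rho$ such that $\dH(\rho,\mu)\le\eps$. Its number of steps is at most
\[
\sum_{j=1}^JN_j\le CJ^2\sigma^2\Bigl(\frac{\Lambda^2}{\eps^4}+\frac{L^2}{\eps^2}\Bigr).
\]
\end{theo}

If $\mu$ is isotropic and $f=0$, one may take $D_0=|x|+\sqrt d$, and the number of steps is $\tilde O(d^2\eps^{-4})$.

We turn to lower bounds for the constant step scheme. The first one concerns the projected case.

\begin{theo}\label{th:box}
Let $d\ge2$ and $R\ge\max(6,\sqrt d)$. Let $\mu$ be uniform on $K=[-R,R]\times[-1,1]^{d-1}$, which lies between balls of radii $1$ and $2R$. Take $f=0$ and $X_0=0$, and let $\lambda_n$ be the law of $\overline X_n$. For all $h>0$, $n\ge1$ and $\eps\in(0,c)$,
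\[
\dH(\lambda_n,\mu)\le\eps\ \Longrightarrow\ n\ge c\,\frac{d^2R^2}{\eps^4},\qquad
\dTV(\lambda_n,\mu)\le\eps\ \Longrightarrow\ n\ge c\,\frac{d^2R^2}{\eps^2}.
\]
\end{theo}

The second one shows that~\eqref{eq:bias} is sharp in total variation.

\begin{theo}\label{th:lower}
Let $d$ be even, and let $r,h>0$ satisfy $d\sqrt h/r\le c$. There is a potential satisfying Assumptions~\ref{ass:V} and~\ref{ass:ball}, with $f=0$, radius $r$ and $M=2d$, such that
\[
\dTV(\rho^h,\mu)\ge c\bigl(d\sqrt h/r\bigr)^{1/2}.
\]
\end{theo}

\begin{rem}
In~\cite{BG2} the weak order is twice the strong order, and one might hope to improve the exponent $\frac14$ of $h$ in~\eqref{eq:bias} to $\frac12$ for total variation. Theorem~\ref{th:lower} excludes this for bounds which are uniform over convex potentials. Its potential depends on $h$, and is not an indicator. For uniform measures on convex bodies, we do not determine the dependence on $\eps$ of the number of steps in total variation: it lies between $\eps^{-2}$ and $\eps^{-4}\log(1/\eps)$.
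\end{rem}

Both upper bounds rest on the decomposition
\begin{equation}\label{eq:decomposition}
\dH(\rho,\mu)\le\dH(\mu_h,\mu)+\dH(\rho,\mu_h)\le\KL(\mu|\mu_h)^{1/2}+\KL(\rho|\mu_h)^{1/2}.
\end{equation}
The first term compares the auxiliary and the exact equations.

\begin{propo}\label{propo:model}
For all $h>0$, one has $\KL(\mu|\mu_h)\le\log(Z_h/Z)\le\delta(h)-\frac12hL^2$.
\end{propo}

The second term compares the scheme and the auxiliary equation. It is estimated by a telescoping sum.

\begin{propo}\label{propo:entropy}
Let the law $\lambda$ of $X_0$ have a finite second moment, and let $\nu$ be a probability measure with a bounded density with respect to $\mu$. For all $h>0$ and $N\ge1$, the measure $\overline\rho_N=\frac1N\sum_{n=1}^N\rho_n$ satisfies
\[
\KL(\overline\rho_N|\mu_h)\le\frac{W_2(\lambda,\nu)^2}{2Nh}+\KL(\nu|\mu)+\delta(h).
\]
\end{propo}

These propositions are proved in Sections~\ref{sec:proof_model} and~\ref{sec:proof_entropy}.

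\section{Estimates for the auxiliary measure and the Kolmogorov equation}\label{sec:aux}

None of the estimates in this section involves the Lipschitz constant of $\nabla V_h$. The first one bounds $\mu_h$ by a mixture of dilations of $\mu$. Let $S>0$ be a random variable with $\PP(S\ge s)=e^{-s^2/(2h)}$ for $s\ge0$.

\begin{lemma}\label{lem:dilation}
For every Borel function $\varphi\ge0$,
\[
\frac1Z\int\varphi\,e^{-V_h}dy\le\E\Bigl[e^{\Lambda S}\int\varphi\Bigl(x+\frac Sr(x-x_\star)\Bigr)e^{-\frac SrV(x)}\mu(dx)\Bigr].
\]
\end{lemma}

The second one converts entropy relative to $\mu_h$ into a distance to $\mu$, using only the Poincar\'e constant of $\mu$. Set $\mathcal T(\rho)=\min\E[\vartheta(|Y-X|/\sigma)]$, where the minimum is taken over couplings $(Y,X)$ of $\rho$ and $\mu$.

\begin{theo}\label{th:transport}
For all $h>0$ and every probability measure $\rho$,
\[
c_0\mathcal T(\rho)\le\KL(\rho|\mu_h)+2\delta(h).
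\]
\end{theo}

The third one concerns $u_n(x)=\E[\varphi(Y_n)\,|\,X_0=x]$, which solves the discrete Kolmogorov equation $u_{n+1}(x)=\E[u_n(\Phi_h(x+\sqrt{2h}\,\xi_1))]$. It is known, see~\cite{AT,FMTT}, and we recall its short proof.

\begin{lemma}\label{lem:Du}
Assume that $\Phi_h$ is $1$-Lipschitz. For every Borel function $\varphi:\R^d\to[0,1]$ and all $n\ge1$,
\[
|u_n(x)-u_n(x')|\le\frac{|x-x'|}{\sqrt{8nh}}.
\]
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:dilation} and of Proposition~\ref{propo:model}}\label{sec:proof_model}

We may assume that $x_\star=0$. Fix $y$, and choose $v$ such that $V_h(y)=V(y-v)+\frac{|v|^2}{2h}$. Let $t=S/r$. On the event $\{S\ge|v|\}$ one has $V(v/t)\le M$, so that by convexity
\[
(1+t)V\Bigl(\frac y{1+t}\Bigr)\le V(y-v)+tV(v/t)\le V(y-v)+tM.
\]
Therefore
\[
e^{-V_h(y)}=e^{-V(y-v)}\PP(S\ge|v|)\le\E\Bigl[e^{tM}e^{-(1+t)V(y/(1+t))}\Bigr].
\]
Multiply by $\varphi(y)$, integrate, and substitute $y=(1+t)x$. Since $e^{tM}(1+t)^d\le e^{\Lambda S}$, Lemma~\ref{lem:dilation} follows.

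The variable $S/\sqrt h$ is distributed as the norm of a standard Gaussian vector of $\R^2$. By Gaussian concentration,
\begin{equation}\label{eq:laplace}
\log\E[e^{aS}]\le a\sqrt{\pi h/2}+a^2h/2,\qquad a\ge0.
\end{equation}
Lemma~\ref{lem:dilation} with $\varphi=1$ then gives $\log(Z_h/Z)\le2\Lambda\sqrt h+\Lambda^2h/2$. Finally, $V_h\le V$ implies $\mu\le(Z_h/Z)\mu_h$. This proves Proposition~\ref{propo:model}.

\subsection{Proof of Theorem~\ref{th:transport}}

We first claim that
\begin{equation}\label{eq:growth}
|x-x_\star|\le8\sigma\bigl(d+M+V(x)\bigr),\qquad x\in\R^d.
\end{equation}
Assume that $V(x)<\infty$. Let $t=1/(d+1+V(x))$, and let $\mu'$ be the image of $\mu$ under $y\mapsto(1-t)y+tx$. Since $V((1-t)y+tx)\le V(y)+tV(x)$,
\[
\frac{d\mu'}{d\mu}\le(1-t)^{-d}e^{tV(x)}\le\exp\Bigl(\frac d{d+V(x)}+\frac{V(x)}{d+V(x)}\Bigr)=e.
\]
If $\overline x$ is the mean of $\mu$, then the mean of $\mu'$ is $\overline x+t(x-\overline x)$. Linear forms of norm one have variance at most $\sigma^2$ under $\mu$, so the Cauchy--Schwarz inequality yields $t|x-\overline x|\le\sqrt e\,\sigma$. Thus $|x-\overline x|\le2\sigma(d+1+V(x))$. Applying this to $x$ and to $x_\star$ gives~\eqref{eq:growth}.

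Let $\varphi$ be bounded and continuous. Since $\vartheta$ is $2$-Lipschitz and $c_0\le\frac1{16}$, the function $Q\varphi$ is $\frac1{8\sigma}$-Lipschitz. By~\eqref{eq:growth},
\[
Q\varphi\Bigl(x+\frac Sr(x-x_\star)\Bigr)\le Q\varphi(x)+\Lambda S+\frac SrV(x).
\]
Apply Lemma~\ref{lem:dilation} to $e^{Q\varphi}$, and use $Z\le Z_h$, \eqref{eq:BGL} and~\eqref{eq:laplace}:
\[
\int e^{Q\varphi}d\mu_h\le\E[e^{2\Lambda S}]\int e^{Q\varphi}d\mu\le\exp\Bigl(2\delta(h)+\int\varphi\,d\mu\Bigr).
\]
The entropy inequality now gives
\[
\int Q\varphi\,d\rho-\int\varphi\,d\mu\le\KL(\rho|\mu_h)+2\delta(h).
\]
By Kantorovich duality, the supremum of the left-hand side over $\varphi$ is $c_0\mathcal T(\rho)$.

\subsection{Proof of Lemma~\ref{lem:Du}}

Let $(X_k,Y_k)$ be given by~\eqref{eq:scheme} with $X_0=x$. Set $X_0'=x'$ and, for $0\le k<n$,
\[
a_k=\frac{X_k-X_k'}{n-k},\qquad Y_{k+1}'=X_k'+a_k+\sqrt{2h}\,\xi_{k+1},\qquad X_{k+1}'=\Phi_h(Y_{k+1}').
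\]
By induction, $|X_k-X_k'|\le\frac{n-k}n|x-x'|$. Thus $|a_k|\le|x-x'|/n$, and $Y_n'=Y_n$. The primed sequence is the scheme started at $x'$ and driven by $(\xi_{k+1}+a_k/\sqrt{2h})_{k<n}$. By the chain rule, the entropy of the law of this input relative to the standard Gaussian law is at most
\[
\sum_{k<n}\frac{\E|a_k|^2}{4h}\le\frac{|x-x'|^2}{4nh}.
\]
The inequality $2\dTV^2\le\KL$ concludes the proof.

\section{Proof of Theorem~\ref{th:constant}}\label{sec:constant}

We first prove the entropy estimate, without any smoothness assumption on $f$. We then pass to the invariant law and to the last iterate.

\subsection{Proof of Proposition~\ref{propo:entropy}}\label{sec:proof_entropy}

Let $y\in\R^d$, $x=\prox_{hg}(y)$, and let $V(z)<\infty$. Since $(y-x)/h\in\partial g(x)$,
\[
|x-z|^2\le|y-z|^2-|y-x|^2+2h\bigl(g(z)-g(x)\bigr).
\]
By convexity of $f$,
\[
|x-h\nabla f(x)-z|^2\le|x-z|^2+2h\bigl(f(z)-f(x)\bigr)+h^2L^2.
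\]
Add these inequalities, and use $V(x)+\frac{|y-x|^2}{2h}\ge V_h(y)$:
\begin{equation}\label{eq:onesided}
|\Phi_h(y)-z|^2\le|y-z|^2-2h\bigl(V_h(y)-V(z)\bigr)+h^2L^2.
\end{equation}
The auxiliary potential is evaluated at the iterate $y$, and the exact potential at the comparison point $z$. Both are finite, even if $y\notin K$.

Let $\lambda_n$ be the law of $X_n$, which has a finite second moment. Integrate~\eqref{eq:onesided} with respect to an optimal coupling of $\rho_{n+1}$ and $\nu$, and then apply~\eqref{eq:heat}:
\begin{multline*}
W_2(\lambda_{n+1},\nu)^2\le W_2(\lambda_n,\nu)^2+h^2L^2\\
-2h\Bigl(\Ent(\rho_{n+1})+\int V_h\,d\rho_{n+1}-\Ent(\nu)-\int V\,d\nu\Bigr).
\end{multline*}
All the terms are finite, and the expression in parentheses is equal to
\[
\KL(\rho_{n+1}|\mu_h)-\KL(\nu|\mu)-\log(Z_h/Z).
\]
By Proposition~\ref{propo:model},
\[
\KL(\rho_{n+1}|\mu_h)\le\frac{W_2(\lambda_n,\nu)^2-W_2(\lambda_{n+1},\nu)^2}{2h}+\KL(\nu|\mu)+\delta(h).
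\]
It remains to average over $0\le n<N$ and to use the convexity of the relative entropy.

\begin{rem}
If $\nabla f(x)$ is replaced at each step by an independent unbiased estimator, with second moment at most $L^2$, then~\eqref{eq:onesided} holds in expectation. Proposition~\ref{propo:entropy} and Theorem~\ref{th:decreasing} therefore also hold for stochastic subgradients, with the same proofs.
\end{rem}

\subsection{Conclusion}

In the interior of $K$, the Hessian of $f$ lies between $0$ and $\beta I$ in the sense of distributions. Since $\beta h\le1$, the map $I-h\nabla f$ is $1$-Lipschitz on $K$, and $\Phi_h$ is $1$-Lipschitz on $\R^d$. The kernel $P(y,\cdot)=\mathcal N(\Phi_h(y),2hI)$ of the chain $(Y_n)$ is thus Feller. By Lemma~\ref{lem:Du},
\begin{equation}\label{eq:mixing}
\dTV\bigl(P^n(y,\cdot),P^n(y',\cdot)\bigr)\le\frac{|\Phi_h(y)-\Phi_h(y')|}{\sqrt{8nh}},
\end{equation}
so there is at most one invariant law.

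Apply Proposition~\ref{propo:entropy} with $X_0=0$ and $\nu=\mu$. The measures $\overline\rho_N$ have bounded entropy relative to $\mu_h$, hence they are tight. A limit point $\rho^h$ is invariant by the Feller property, and $\KL(\rho^h|\mu_h)\le\delta(h)$ by lower semicontinuity. Together with~\eqref{eq:decomposition} and Proposition~\ref{propo:model}, this proves~\eqref{eq:bias}.

If $K$ is contained in a ball of radius $R$, the range of $\Phi_h$ has diameter at most $2R$. The right-hand side of~\eqref{eq:mixing} is then at most $\frac12$ for $n=n_0=\lceil2R^2/h\rceil$. Consequently
\[
\dH(\rho_n,\rho^h)^2\le2\,\dTV(\rho_n,\rho^h)\le2^{1-\lfloor(n-1)/n_0\rfloor}.
\]
For the stated step size, $\delta(h)\le\eps^2/16$, so $\dH(\rho^h,\mu)\le\eps/2$. Moreover $h\le r^2\le R^2$, so $\dH(\rho_n,\rho^h)\le\eps/2$ for $n\ge CR^2h^{-1}\log(2/\eps)$. Theorem~\ref{th:constant} is proved.

\section{Proof of Theorem~\ref{th:decreasing}}\label{sec:decreasing}

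Each stage halves a bound on the cost $\mathcal T$, after a small mass $\eta$ has been discarded. The early stages cover long time intervals, but they tolerate a large bias and thus use large steps.

\subsection{Choice of the parameters}

Set $A=5/c_0\ge80$, $\eta=\eps^2/(32J)$, and $\delta_j=2^{J-j}\eps^2/16$ for $0\le j\le J$. Note that $2\eta\le\delta_j$ for all $j$. Define $h_j$ and $N_j$ by
\begin{equation}\label{eq:parameters}
\delta(h_j)=\delta_j,\qquad N_j=\Bigl\lceil\frac{4A^2\sigma^2\delta_j}{\eta h_j}\Bigr\rceil.
\end{equation}
By~\eqref{eq:delta}, $\delta_j/h_j\le16\Lambda^2/\delta_j+2(\Lambda^2+L^2)$. Hence
\[
\sum_{j=1}^JN_j\le J+\frac{CJ\sigma^2}{\eps^2}\Bigl(\frac{\Lambda^2}{\eps^2}+J(\Lambda^2+L^2)\Bigr).
\]
Taking $|x-x_\star|=r$ in~\eqref{eq:growth} shows that $\sigma\Lambda\ge\frac1{16}$. The bound on the number of steps follows.

\subsection{Estimates for one stage}

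\begin{lemma}\label{lem:stage}
Let $1\le j\le J$, and let $\lambda$ satisfy $\mathcal T(\lambda)\le A\delta_{j-1}$. There is a probability measure $\lambda'$, with $\lambda\ge(1-\eta)\lambda'$, such that the output law $\rho'$ of stage $j$ started from $\lambda'$ satisfies
\[
\KL(\rho'|\mu_{h_j})\le3\delta_j,\qquad\mathcal T(\rho')\le A\delta_j.
\]
\end{lemma}

\begin{proof}
Let $(Y,X)$ be an optimal coupling for $\mathcal T(\lambda)$, and set $s=|Y-X|/\sigma$ and $D=2A\delta_j/\eta\ge1$. Since $\E[\vartheta(s)]\le2A\delta_j$, one has $\PP(s>D)\le\eta$. Let $\lambda'$ and $\nu$ be the laws of $Y$ and $X$ conditionally on $\{s\le D\}$. Then $\lambda\ge(1-\eta)\lambda'$ and $\mu\ge(1-\eta)\nu$. Thus
\[
\KL(\nu|\mu)\le-\log(1-\eta)\le2\eta\le\delta_j.
\]
Since $s^2\le D\vartheta(s)$ on $\{s\le D\}$,
\[
W_2(\lambda',\nu)^2\le\frac{2A\delta_jD\sigma^2}{1-\eta}\le\frac{8A^2\sigma^2\delta_j^2}{\eta}\le2N_jh_j\delta_j.
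\]
In particular, $\lambda'$ has a finite second moment. Proposition~\ref{propo:entropy} gives $\KL(\rho'|\mu_{h_j})\le3\delta_j$, and Theorem~\ref{th:transport} then gives $c_0\mathcal T(\rho')\le5\delta_j$.
\end{proof}

\subsection{Conclusion}

The cost $\mathcal T$ of the Dirac mass at $x$ is at most $D_0/\sigma\le2^J\eps^2\le A\delta_0$. Each stage is a Markov kernel, so Lemma~\ref{lem:stage} can be iterated. We obtain a probability measure $\rho'$ such that
\[
\rho\ge(1-\eta)^J\rho',\qquad\KL(\rho'|\mu_{h_J})\le3\delta_J.
\]
Then $\dH(\rho,\rho')^2\le2J\eta=\delta_J$. By~\eqref{eq:decomposition} and Proposition~\ref{propo:model},
\[
\dH(\rho,\mu)\le(2+\sqrt3)\sqrt{\delta_J}\le\eps.
\]
Theorem~\ref{th:decreasing} is proved.

\section{Proof of Theorem~\ref{th:box}}\label{sec:box}

Here $\overline X_n=X_n$, and the coordinates are independent. Under either hypothesis, we may assume that $\dTV(\lambda_n,\mu)\le\frac14$.

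\subsection*{The long coordinate}

Since the projection decreases absolute values, $\E|X_n^1|^2\le2nh$. On the other hand, $\PP(|X_n^1|\ge R/2)\ge\frac12-\frac14$. Therefore
\begin{equation}\label{eq:time}
nh\ge R^2/32\ge1.
\end{equation}

\subsection*{The short coordinates}

Let $x_k,y_k$ be the second coordinates of $X_k,Y_k$, and let $p_k=\PP(|x_k|=1)$. For a standard Gaussian variable $\xi$, the law of $\min(1,|x+\sqrt{2h}\,\xi|)$ is stochastically increasing in $|x|$. Since $x_0=0$, the sequence $(p_k)$ is nondecreasing.

Conditionally on $x_k$ and on $\{|y_{k+1}|>1\}$, the overshoot $|y_{k+1}|-1$ is stochastically smaller than $\sqrt{2h}\,|\xi|$, because the Gaussian tail is log-concave. Hence
\[
\E[x_{k+1}^2]-\E[x_k^2]=2h-\E\bigl[(y_{k+1}^2-1)_+\bigr]\ge2h-(2\sqrt{2h}+2h)p_{k+1}.
\]
Sum over $k<n$, and use $\E[x_n^2]\le1\le nh$. We obtain
\[
p_n\ge\frac h{2\sqrt{2h}+2h}\ge\frac15\min(1,\sqrt h).
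\]

\subsection*{Conclusion}

By independence,
\[
\lambda_n(\partial K)\ge1-(1-p_n)^{d-1}\ge c\min(1,d\sqrt h).
\]
Since $\mu(\partial K)=0$, this is a lower bound for both $\dTV(\lambda_n,\mu)$ and $\dH(\lambda_n,\mu)^2$. For small $\eps$, the two hypotheses of the theorem thus imply $d\sqrt h\le C\eps^2$ and $d\sqrt h\le C\eps$, respectively. The result follows from~\eqref{eq:time}.

\section{Proof of Theorem~\ref{th:lower}}\label{sec:lower}

By scaling, we may assume that $h=1$ and $r=\ell$, where $\ell/d$ is larger than a universal constant. The potential is a sum of $d/2$ copies of a potential on $\R^2$, with one slow and one fast variable. The fast variable meets a wall whose shape depends periodically on the slow one. For the exact equation, the resulting mean force has average zero over a period. For the scheme it does not. The mechanism resembles the adiabatic ratchets of~\cite{Parrondo}.

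The construction is given in Section~\ref{sec:lower1}, and the error is estimated in Section~\ref{sec:lower2}. Two lemmas are proved in Section~\ref{sec:lower3}.

\subsection{Construction of the potential}\label{sec:lower1}

Let $a,b$ be smooth functions on $[0,\infty)$ which vanish on $[1,\infty)$, and which are bounded by $\frac12$ together with their first two derivatives. Let $\kappa\in(0,1)$. For $\theta\in\R$ and $w\ge0$, set
\[
U(\theta,w)=(2-w)_+^3+a(w)\cos\theta+b(w)\sin\theta.
\]
Subscripts of $U$ denote partial derivatives. Define
\[
\mathcal V(\theta,v)=\frac v\ell+\kappa U(\theta,v-\theta^2)\quad\text{if }v\ge\theta^2,\qquad\mathcal V(\theta,v)=+\infty\quad\text{otherwise}.
\]
The function $U(\theta,\cdot)$ is convex, nonincreasing, and vanishes on $[2,\infty)$. The function $\mathcal V$ is convex. Indeed, its second derivative in the direction $(s,t+2\theta s)$ is $\kappa$ times
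\[
(U_{\theta\theta}-2U_w)s^2+2U_{\theta w}st+U_{ww}t^2.
\]
This is at least $3s^2-2|st|+5t^2\ge0$ if $w\le1$, and it is equal to $-2U_ws^2+U_{ww}t^2\ge0$ if $w\ge1$.

For $\tau\in(0,1/\ell]$, let $V^\tau(z,v)=\mathcal V(\tau z,v)$, and let $V=\sum_{i=1}^{d/2}V^\tau(z_i,v_i)$. Then $V\ge0$. On the ball of radius $\ell$ centered at the point with $z_i=0$ and $v_i=3\ell$, one has $V=\sum_iv_i/\ell\le2d$. Hence Assumption~\ref{ass:ball} holds with $r=\ell$ and $M=2d$.

When $\theta$ is frozen, the scheme for the fast variable is, after a translation, the Markov chain
\begin{equation}\label{eq:frozen}
y_{k+1}=T_\theta(y_k)+\zeta_{k+1},\qquad T_\theta(y)=\operatorname*{argmin}_{w\ge0}\Bigl(\kappa U(\theta,w)+\frac{(w-y)^2}2\Bigr).
\end{equation}
Here the $\zeta_k$ are independent copies of a variable $\zeta$ with law $\mathcal N(-1/\ell,2)$, whose density is denoted by $\gamma_\ell$. The map $T_\theta$ is nondecreasing, and the optimality condition gives
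\begin{equation}\label{eq:T}
\begin{gathered}
y_+\le T_\theta(y)\le y_++C\kappa,\qquad T_\theta(y)=y_+\ \text{ for }y\notin(-C\kappa,2),\\
T_\theta(y)=y-\kappa U_w(\theta,y)+O(\kappa^2)\ \text{ for }y\in(0,2).
\end{gathered}
\end{equation}
The transition density of~\eqref{eq:frozen} is positive, and the expected increment of $y^2$ is at most $-|y|/\ell$ for large $|y|$. There is therefore a unique invariant density $m_\theta$, and it has a finite first moment. By invariance,
\begin{equation}\label{eq:balance}
\int\bigl(T_\theta(y)-y\bigr)m_\theta(y)dy=\frac1\ell.
\end{equation}
Define the $2\pi$-periodic function
\[
F(\theta)=\kappa\int U_\theta\bigl(\theta,T_\theta(y)\bigr)m_\theta(y)dy.
\]

\begin{lemma}\label{lem:force}
One can choose $a,b,\kappa$, independently of $\ell$, so that for all large $\ell$,
\[
\sup_\theta|F(\theta)|\le\frac C\ell,\qquad\Bigl|\int_0^{2\pi}F(\theta)d\theta\Bigr|\ge\frac c\ell.
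\]
\end{lemma}

\begin{lemma}\label{lem:averaging}
Fix $\ell\ge2$, and let $Y=(Y^1,Y^2)$ follow the invariant law of the scheme for $V^\tau$. As $\tau\to0$, the law of $\tau Y^1$ converges weakly to
\[
q(d\theta)\propto\exp\Bigl(-\frac{\theta^2}\ell-\int_0^\theta F\Bigr)d\theta.
\]
\end{lemma}

\subsection{Estimate of the error}\label{sec:lower2}

Under the Gibbs measure of $V^\tau$, the law $q_0$ of $\theta=\tau z$ does not depend on $\tau$. Its density is proportional to
\[
e^{-\theta^2/\ell}\,\frac1\ell\int_0^\infty e^{-w/\ell-\kappa U(\theta,w)}dw=e^{-\theta^2/\ell}\bigl(1+O(1/\ell)\bigr).
\]
By Lemma~\ref{lem:force}, $\int_0^\theta F=\alpha\theta/\ell+O(1/\ell)$ uniformly in $\theta$, with $c\le|\alpha|\le C$. Thus $q_0$ and $q$ are within total variation distance $C/\ell$ of $\mathcal N(0,\ell/2)$ and $\mathcal N(-\alpha/2,\ell/2)$, respectively.

The invariant law $\rho^h$ for $V$ is a product of $d/2$ identical factors. By Lemma~\ref{lem:averaging}, and since total variation is lower semicontinuous for weak convergence,
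\[
\liminf_{\tau\to0}\dTV(\rho^h,\mu)\ge\dTV\bigl(q^{\otimes d/2},q_0^{\otimes d/2}\bigr)\ge c\sqrt{\frac d\ell}-C\frac d\ell.
\]
Since $d/\ell$ is small, the first term dominates. Choosing $\tau$ small enough proves Theorem~\ref{th:lower}.

\subsection{Proof of Lemmas~\ref{lem:force} and~\ref{lem:averaging}}\label{sec:lower3}

\begin{proof}[Proof of Lemma~\ref{lem:force}]
We expand $F$ in powers of $\kappa$, uniformly in $\ell\ge1$ and $\theta$. Let $m$ be the invariant density for $\kappa=0$, in which case $T_\theta(y)=y_+$.

\emph{Bounds near the wall.} For $B>0$, $w\ge0$ and $y\le B$,
\begin{equation}\label{eq:kernel}
\gamma_\ell(y-w)\le C\,\PP(w+\zeta\le B+1).
\end{equation}
Indeed, the probability is bounded below if $w\le B+2$. Otherwise $\gamma_\ell(\cdot-w)$ is increasing on $(-\infty,B+1]$, and it suffices to integrate it over $[B,B+1]$.

Let $y_0$ have density $m_\theta$. By~\eqref{eq:T} and~\eqref{eq:balance},
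\[
\frac1\ell\ge\E[(y_0)_-]=\E\bigl[(T_\theta(y_0)+\zeta)_-\bigr]\ge c\,\PP(T_\theta(y_0)\le3)=c\,\PP(y_0\le3).
\]
Since $m_\theta(y)=\E[\gamma_\ell(y-T_\theta(y_0))]$, inequality~\eqref{eq:kernel} gives $m_\theta\le C/\ell$ on $(-\infty,2]$. The last display also proves that $|F|\le C/\ell$. By~\eqref{eq:T}, for every function $\chi$ on $[0,\infty)$ with bounded first and second derivatives,
\begin{equation}\label{eq:taylor}
\int\bigl(\chi(T_\theta(y))-\chi(y_+)\bigr)m_\theta(y)dy=-\kappa\int_0^2U_w\chi'm_\theta\,dy+O\Bigl(\frac{\kappa^2}\ell\bigl(\|\chi'\|_\infty+\|\chi''\|_\infty\bigr)\Bigr).
\end{equation}

\emph{The Green function.} For $w\ge0$, let $S_k=w+\zeta_1+\dots+\zeta_k$. For $y>0$, let $G_\ell(w,y)$ be the sum over $k\ge1$ of the densities at $y$ of $S_k$ on the event $\{S_1,\ldots,S_{k-1}>0\}$. We allow $\ell=\infty$. Each visit to $(0,B+1]$ is followed by an exit from $(0,\infty)$ with a probability bounded below in terms of $B$. By~\eqref{eq:kernel}, $G_\ell$ is therefore bounded on $[0,\infty)\times(0,B]$, uniformly in $\ell$. The identity
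\[
\gamma_\ell(t)=\gamma_\infty(t)\,e^{-t/(2\ell)}\,e^{-1/(4\ell^2)}
\]
and monotone convergence show that $G_\ell\to G_\infty$ pointwise. The kernel $G_\infty$ is positive and symmetric on $(0,\infty)^2$.

For $\kappa=0$, the chain regenerates at each visit to $(-\infty,0]$. Hence
\begin{equation}\label{eq:regeneration}
m(y)=p_\ell\,G_\ell(0,y)\quad\text{for }y>0,\qquad p_\ell=\int_{-\infty}^0m(y)dy\ge\frac c\ell.
\end{equation}
The lower bound holds because $\int y_-m\,dy=1/\ell$ by~\eqref{eq:balance}, while $\E[(w+\zeta)_-]\le C\,\PP(w+\zeta\le0)$ for all $w\ge0$.

\emph{The Poisson equation.} Let $\varphi$ be Lipschitz, and constant on $(-\infty,0]$ and on $[2,\infty)$. Let $\chi$ satisfy
\[
\chi'(w)=\int_0^2G_\ell(w,y)\varphi'(y)dy,\qquad w\ge0,
\]
and set $\psi(y)=\varphi(y)+\chi(y_+)$. Conditioning on the first step of the walk gives $\chi'(w)=\E[\psi'(w+\zeta)]$. This has two consequences. First, $\|\chi'\|_\infty+\|\chi''\|_\infty\le C\|\varphi'\|_{L^1}$, by the bound on $G_\ell$ and by differentiation of the Gaussian density. Second, $\E[\psi(w+\zeta)]-\chi(w)$ is a constant. The invariance of $m$ identifies this constant as $\int\varphi m$. The invariance of $m_\theta$ then yields
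\begin{equation}\label{eq:poisson}
\int\varphi\,(m_\theta-m)dy=\int\bigl(\chi(T_\theta(y))-\chi(y_+)\bigr)m_\theta(y)dy.
\end{equation}
By~\eqref{eq:taylor}, this quantity is at most $C\kappa\|\varphi'\|_{L^1}/\ell$ in absolute value. By approximation, the same bound holds if $\varphi$ has a jump at $0$, with the total variation of $\varphi$ in place of $\|\varphi'\|_{L^1}$. Applying this to $\mathbf 1_{(0,\infty)}U_w\chi'$, we see that $m_\theta$ may be replaced by $m$ in the right-hand side of~\eqref{eq:taylor}, for every admissible $\chi$.

\emph{Expansion of $F$.} Use~\eqref{eq:taylor} with $\chi=U_\theta(\theta,\cdot)$. Then use~\eqref{eq:poisson} with $\varphi(y)=U_\theta(\theta,y_+)$, followed by~\eqref{eq:taylor}. We obtain
\begin{multline*}
F(\theta)=\kappa\int U_\theta(\theta,y_+)m(y)dy-\kappa^2\int_0^2(U_wU_{\theta w})(\theta,y)m(y)dy\\
-\kappa^2\int_0^2\!\!\int_0^2U_w(\theta,y)U_{\theta w}(\theta,y')\,m(y)G_\ell(y,y')\,dy\,dy'+O(\kappa^3/\ell).
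\end{multline*}
The first two terms are derivatives of periodic functions of $\theta$. By~\eqref{eq:regeneration} and the definition of $U$,
\begin{equation}\label{eq:holonomy}
\int_0^{2\pi}F(\theta)d\theta=-\pi\kappa^2p_\ell I_\ell+O(\kappa^3/\ell),
\end{equation}
where
\[
I_\ell=\int_0^1\!\!\int_0^1\bigl(a'(y)b'(y')-b'(y)a'(y')\bigr)G_\ell(0,y)G_\ell(y,y')\,dy\,dy'.
\]
By dominated convergence and the symmetry of $G_\infty$, as $\ell\to\infty$ the number $I_\ell$ tends to
\[
I_\infty=\int_0^1\!\!\int_0^1a'(y)b'(y')\,G_\infty(y,y')\bigl(G_\infty(0,y)-G_\infty(0,y')\bigr)dy\,dy'.
\]

\emph{Choice of $a$, $b$ and $\kappa$.} For $y>0$,
\[
G_\infty(0,y)=\gamma_\infty(y)+\int_0^\infty G_\infty(0,t)\gamma_\infty(y-t)dt.
\]
After division by $\gamma_\infty(y)$, the integral is a Laplace transform which is finite on $(0,\infty)$. Thus $G_\infty(0,\cdot)$ is real analytic there. If it were constant on $(0,1)$, it would be constant on $(0,\infty)$. Then $\gamma_\infty(y)$ would be proportional to $\int_y^\infty\gamma_\infty$, which is false.

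There are therefore two intervals in $(0,1)$ such that $G_\infty(0,y)>G_\infty(0,y')$ for all $y$ in the first and $y'$ in the second. Choose for $a'$ and $b'$ small, smooth, nonnegative, nonzero functions supported in these intervals. Then $I_\infty>0$. By~\eqref{eq:regeneration} and~\eqref{eq:holonomy}, any sufficiently small fixed $\kappa$ has the required property.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:averaging}]
In this proof, constants may depend on $\ell$ but not on $\tau$. Write $\Phi_1(Y)=(\theta/\tau,v)$, and set
\[
\Theta=\tau Y^1,\qquad w=v-\theta^2,\qquad y=Y^2-\theta^2-1/\ell.
\]
The optimality conditions for the proximal map are
\begin{equation}\label{eq:optimality}
w=T_\theta(y),\qquad\Theta=\theta+\tau^2p,\qquad p=\kappa U_\theta(\theta,w)+2\theta(w-y).
\end{equation}
Since $w\ge y$, they imply $|\theta|\le|\Theta|+C\tau^2$. If $(\xi^1,\xi^2)$ is an independent standard Gaussian vector, invariance means that
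\begin{equation}\label{eq:invariance}
(\Theta,Y^2)\ \text{ has the same law as }\ (\theta+\sqrt2\,\tau\xi^1,\,v+\sqrt2\,\xi^2).
\end{equation}

\emph{Tightness.} Let $\widetilde V$ be the Moreau envelope $V_1^\tau$ minus its minimum. By convexity, a dilation about a minimizer gives $\int e^{-\widetilde V/2}\le4\int e^{-\widetilde V}$. The entropy inequality and~\eqref{eq:bias} yield $\E[\widetilde V(Y)]\le2(\delta(1)+\log4)\le C$. The minimum of $V_1^\tau$ does not depend on $\tau$, and
\[
V_1^\tau(Y)\ge\frac v\ell+\frac{(Y^2-v)^2}2,\qquad v\ge\theta^2.
\]
Hence the laws of $(\theta,y)$ are tight, and $w-y=v-Y^2+1/\ell$ is bounded in $L^2$.

Consider a sequence $\tau\to0$ along which $(\theta,y)$ converges in law to some $(\overline\theta,\overline y)$. By~\eqref{eq:optimality}, $\Theta-\theta\to0$ in probability. Passing to the limit in~\eqref{eq:invariance} shows that $(\overline\theta,\overline y)$ has the same law as $(\overline\theta,T_{\overline\theta}(\overline y)+\zeta)$, with $\zeta$ independent. The conditional law of $\overline y$ given $\overline\theta$ is thus $m_{\overline\theta}$.

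\emph{Identification of the limit.} Let $\varphi$ be smooth and compactly supported. By~\eqref{eq:optimality} and~\eqref{eq:invariance},
\[
\E\bigl[\varphi(\theta+\tau^2p)-\varphi(\theta)\bigr]=\E\bigl[\varphi(\theta+\sqrt2\,\tau\xi^1)-\varphi(\theta)\bigr].
\]
Since $|\theta|\le|\Theta|+C\tau^2$, the integrand on the left vanishes unless $\theta$ lies in a fixed compact set. On that event, $p$ is bounded in $L^2$. Taylor's formula therefore gives
\[
\E\bigl[\varphi''(\theta)-p\,\varphi'(\theta)\bigr]=O(\tau).
\]
The $L^2$ bound allows us to pass to the limit. By~\eqref{eq:balance} and the definition of $F$, the law $\overline q$ of $\overline\theta$ satisfies
\[
\int\bigl(\varphi''-\mathcal W'\varphi'\bigr)d\overline q=0,\qquad\mathcal W(\theta)=\frac{\theta^2}\ell+\int_0^\theta F.
\]
Thus $\overline q'+\mathcal W'\overline q$ is constant in the sense of distributions, and $\overline q$ has a density of the form $e^{-\mathcal W(\theta)}\bigl(k_1+k_2\int_0^\theta e^{\mathcal W}\bigr)$. Nonnegativity as $\theta\to\pm\infty$ forces $k_2=0$, so $\overline q=q$. The limit does not depend on the sequence, and $\tau Y^1=\Theta$ has the same limit as $\theta$. This proves Lemma~\ref{lem:averaging}.
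\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} J.~M. Altschuler and K.~Talwar. Resolving the mixing time of the Langevin algorithm to its stationary distribution for log-concave sampling. \emph{Conference on Learning Theory}, 2023.

\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Second edition, Birkh\"auser, 2008.

\bibitem{Bernton} E.~Bernton. Langevin Monte Carlo and JKO splitting. \emph{Conference on Learning Theory}, 2018.

\bibitem{BGL} S.~G. Bobkov, I.~Gentil and M.~Ledoux. Hypercontractivity of Hamilton--Jacobi equations. \emph{J. Math. Pures Appl.} 80, 2001.

\bibitem{BG1} C.-E. Br\'ehier and L.~Gouden\`ege. Analysis of some splitting schemes for the stochastic Allen--Cahn equation. \emph{Discrete Contin. Dyn. Syst. Ser. B} 24, 2019.

\bibitem{BG2} C.-E. Br\'ehier and L.~Gouden\`ege. Weak convergence rates of splitting schemes for the stochastic Allen--Cahn equation. \emph{BIT Numer. Math.} 60, 2020.

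\bibitem{BDMP} N.~Brosse, A.~Durmus, \'E.~Moulines and M.~Pereyra. Sampling from a log-concave distribution with compact support with proximal Langevin Monte Carlo. \emph{Conference on Learning Theory}, 2017.

\bibitem{BEL} S.~Bubeck, R.~Eldan and J.~Lehec. Sampling from a log-concave distribution with projected Langevin Monte Carlo. \emph{Discrete Comput. Geom.} 59, 2018. arXiv:1507.02564.

\bibitem{DMM} A.~Durmus, S.~Majewski and B.~Miasojedow. Analysis of Langevin Monte Carlo via convex optimization. \emph{J. Mach. Learn. Res.} 20, 2019.

\bibitem{FMTT} V.~Feldman, I.~Mironov, K.~Talwar and A.~Thakurta. Privacy amplification by iteration. \emph{Symposium on Foundations of Computer Science}, 2018.

\bibitem{Klartag} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inven. Anal.}, 2023.

\bibitem{KV} Y.~Kook and S.~S. Vempala. Faster logconcave sampling from a cold start in high dimension. \emph{Symposium on Foundations of Computer Science}, 2025.

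\bibitem{KVZ} Y.~Kook, S.~S. Vempala and M.~S. Zhang. In-and-Out: algorithmic diffusion for sampling convex bodies. \emph{Advances in Neural Information Processing Systems}, 2024.

\bibitem{LeeV} Y.~T. Lee and S.~S. Vempala. Eldan's stochastic localization and the KLS conjecture: isoperimetry, concentration and mixing. \emph{Ann. of Math.} 199, 2024.

\bibitem{Lehec} J.~Lehec. The Langevin Monte Carlo algorithm in the non-smooth log-concave case. \emph{Ann. Appl. Probab.} 33, 2023. arXiv:2101.10695.

\bibitem{LV06} L.~Lov\'asz and S.~Vempala. Hit-and-run from a corner. \emph{SIAM J. Comput.} 35, 2006.

\bibitem{LV07} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30, 2007.

\bibitem{Parrondo} J.~M.~R. Parrondo. Reversible ratchets as Brownian particles in an adiabatically changing periodic potential. \emph{Phys. Rev. E} 57, 1998.

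\bibitem{Pereyra} M.~Pereyra. Proximal Markov chain Monte Carlo algorithms. \emph{Stat. Comput.} 26, 2016.

\bibitem{REKC} P.~Rolland, A.~Eftekhari, A.~Kavis and V.~Cevher. Double-loop unadjusted Langevin algorithm. \emph{International Conference on Machine Learning}, 2020.

\bibitem{SR} A.~Salim and P.~Richt\'arik. Primal dual interpretation of the proximal stochastic gradient Langevin algorithm. \emph{Advances in Neural Information Processing Systems}, 2020.

\end{thebibliography}

\end{document}
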